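\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\A{{\bf A}}
\def\one{{\bf 1}}
\def\endproof{\hfill$\square$\medskip}

\begin{document}
\begin{center}{\LARGE\bf Fractional integration with polynomial kernels\\ on the plane}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the $L^p\to L^q$ norm of convolution with any product of real powers of polynomials on $\R^2$, for all $1<p<q<\infty$. It is comparable to a characteristic of Muckenhoupt type taken over parallelograms. All endpoints are included, and the constants do not depend on the coefficients. The same holds for every nonnegative kernel definable in a polynomially bounded o-minimal structure.
\end{abstract}

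\section{Introduction}
Let $K\ge0$ on $\R^2$ and let $1<p<q<\infty$. We study the inequality
\begin{equation}\label{norm}
\|K*f\|_q\le C\|f\|_p ,
\end{equation}
and write $\theta=\frac1p-\frac1q$. For $K(z)=|z|^{2\theta-2}$, it is the theorem of Hardy and Littlewood \cite{HL} and Sobolev \cite{So}. The following form is due to O'Neil \cite{ON}.

\medskip
{\bf Theorem A.} {\it If $K\in L^{1/(1-\theta),\infty}(\R^2)$, then \eqref{norm} holds.}
\medskip

This condition is far from necessary. It misses the product kernel $|xy|^{\theta-1}$. It also misses the gain that occurs when $K$ is singular along a curved arc, found by Strichartz \cite{Str} and Littman \cite{Li}. Stein \cite{St} raised the general problem of characterizing the positive measures that improve integrability under convolution.

Much is known when the singularity is carried by a given curve. Fractional integrals along curves were studied by Ricci and Stein \cite{RS}, Christ \cite{Ch}, and Seeger and Wainger \cite{SW}. Oberlin obtained uniform bounds for affine arclength \cite{Ob1} and brought in conditions on the mass of parallelograms \cite{Ob2}. For weighted measures on algebraic varieties, Gressman \cite{Gr} proved a necessary and sufficient testing condition on one line of exponents. For plane curves this is the line $q=2p$, together with its dual. Singular integrals built from negative powers of analytic functions were treated by Greenblatt \cite{Gb}.

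In this paper we consider
\begin{equation}\label{model}
K(z)=\one_E(z)\prod_{i=1}^n|P_i(z)|^{a_i},\qquad a_i\in\R,
\end{equation}
where the $P_i$ are arbitrary polynomials and $E$ is semialgebraic. Such a kernel may have several singular branches, flat or curved, tangent to one another at a point or at infinity. To our knowledge, no necessary and sufficient condition for \eqref{norm} was known even for $K=|P|^{-a}$ with a general $P$. We give one for all exponents, with uniform constants.

\section{Statement of main result}
Fix a polynomially bounded o-minimal expansion of the real field, and call its definable sets and functions {\it tame}. The reader may take the structure generated by the restricted analytic functions and all real powers \cite{Mi}. A {\it tame family} of kernels is given by $K_t(z)=K(t,z)$, where $K\colon\R^m\times\R^2\to[0,\infty)$ is tame.

The kernels \eqref{model} form a tame family once we fix the $a_i$, and bound the degrees of the $P_i$ and the complexity of $E$. Here $t$ lists all the coefficients, and $K=0$ where some $P_i$ vanishes.

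\medskip
$\diamond$ {\small Constants implied by $\lesssim$ and $\approx$ depend on $p$, $q$ and the family, but never on $t$.}
\medskip

Put
\begin{equation}\label{kappa}
\kappa=\min\Big\{1,\ 2-\frac2p+\frac1q,\ 1-\frac1p+\frac2q\Big\}.
\end{equation}
Then $1-\theta<\kappa\le1$. We have $\kappa=1$ exactly when $(\frac1p,\frac1q)$ belongs to the closed triangle $\Delta$ with vertices $(0,0)$, $(1,1)$, $(\frac23,\frac13)$. With $B$ ranging over all parallelograms, define
\begin{equation}\label{char}
\A_{pq}(K)=\begin{cases}
\displaystyle\sup_B\ |B|^{1-\theta}\,\frac1{|B|}\int_BK,&\kappa=1,\\[3ex]
\displaystyle\sup_B\ \sup_{\lambda>0}\ |B|^{1-\theta}\,\lambda\left(\frac{|B\cap\{K>\lambda\}|}{|B|}\right)^{\kappa},&\kappa<1.
\end{cases}
\end{equation}

{\bf Theorem A*.} {\it Let $K$ belong to a tame family and let $1<p<q<\infty$. The following are equivalent.

{\bf 1.} $\A_{pq}(K)<\infty$.

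{\bf 2.} There is a $C$ such that, for every parallelogram $B$,
\begin{equation}\label{test}
\|K*\one_B\|_{q,\infty}\le C|B|^{1/p},\qquad \|K*\one_B\|_{p',\infty}\le C|B|^{1/q'}.
\end{equation}

{\bf 3.} The inequality \eqref{norm} holds.

\noindent Moreover, the best constants in \eqref{test} and \eqref{norm} are both $\approx\A_{pq}(K)$.}

\begin{remark}
The other exponents are classical. The norm is $\|K\|_1$ for $p=q$, $\|K\|_q$ for $p=1$, and $\|K\|_{p'}$ for $q=\infty$. By Theorem A*, restricted weak type implies strong type for a tame kernel whenever $1<p<q<\infty$.
\end{remark}

\begin{remark}\label{sharp}
Polynomial boundedness cannot be dropped. The kernel equal to $x^{-1/2}$ on $\{x>3,\ 0<y-x\log x<1\}$, and to zero elsewhere, is definable in the o-minimal real exponential field. It has $\A_{2,4}(K)<\infty$, but it does not map $L^2$ to $L^4$.
\end{remark}

Here are two cases in which the characteristic can be computed.

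\begin{cor}\label{cor1}
Let $P\not\equiv0$ have degree at most $m$, and let $0<a<\kappa/m$. The $L^p\to L^q$ norm of convolution with $|P|^{-a}$ is comparable to
$$\sup_B|B|^{1-\theta}\big(\max_B|P|\big)^{-a},$$
with constants depending only on $p,q,a,m$.
\end{cor}

\begin{cor}\label{cor2}
Let $P=x^{m_1}y^{m_2}\prod_i(y^b-\lambda_ix^c)^{n_i}$, where $b\ne c$ are coprime positive integers and the $\lambda_i$ are distinct nonzero complex numbers. Put $d=bm_1+cm_2+bc\sum n_i$. Let $n$ be the largest $n_i$ with $\lambda_i$ real, or $0$ if there is none. For $a>0$, the kernel $|P|^{-a}$ satisfies \eqref{norm} if and only if
\begin{equation}\label{explicit}
ad=(b+c)(1-\theta),\qquad a\max\{m_1,m_2\}\le1-\theta,\qquad an\le\kappa,\qquad an<1.
\end{equation}
\end{cor}

{\bf Sketch of Proof.} Section 3 splits $K$ into boundedly many pieces, each of which decreases away from one curve. Section 4 shows that \eqref{test} controls the characteristic. In Section 5 we sum the dyadic arcs of a curve. Their norms need not decay, but the interaction of two arcs decays geometrically in the ratio of their eccentricities. Section 6 treats two model kernels, and Section 7 dominates each piece of $K$ by these models.

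Since all kernels are nonnegative, we take $f\ge0$. Composing $K$ with an affine map $z\mapsto Mz+z_0$ multiplies $\A_{pq}(K)$ and both best constants by $|\det M|^{\theta-1}$. We may therefore change affine coordinates freely.

\section{Decomposition along curves}
We use $C^2$ cell decomposition and the uniform finiteness that it implies \cite{DM}. We also use the following result of van den Dries and Speissegger \cite[Theorem 2.1]{DS}.

\medskip
{\bf Preparation Theorem.} {\it Let $f_1,\dots,f_k\colon\R^{n}\times\R\to\R$ be tame. Then $\R^{n+1}$ is a finite union of tame sets, on each of which
$$f_i(w,s)=a_i(w)\,|s-c(w)|^{\beta_i}\,e_i(w,s),\qquad \tfrac12<e_i<\tfrac32,\qquad s\neq c(w).$$
Here $a_i$ and $c$ are tame, and the $\beta_i$ are real constants.}
\medskip

After a refinement, these sets may be taken to be the cells of a decomposition.

Let $I_j=[2^j,2^{j+1}]$. Let $J$ be the interior of the union of the $I_j$ over a set of consecutive integers. A {\it normal piece} is a kernel that vanishes for $x\notin J$ and equals $k(x,y-\gamma(x))$ for $x\in J$, where:

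\medskip
{\bf (N1)} $k(x,s)=0$ for $s\le0$, and $k(x,s)$ is nonnegative and nonincreasing in $s>0$.

{\bf (N2)} $k(x,s)\le C_0\,k(x',s/C_0)$ whenever $x,x'\in J$ lie in the same $I_j$.

{\bf (N3)} $\gamma\in C^2(J)$. Either $\gamma''\equiv0$, or $C_0^{-1}x^\nu\le|\gamma''(x)|\le C_0x^\nu$ on $J$ for some $\nu\ne-1$.

\begin{lemma}\label{decomp}
If $K$ belongs to a tame family and $\A_{pq}(K)<\infty$, then $K$ is almost everywhere a sum of at most $N$ kernels, each of which is a normal piece in suitable affine coordinates. The numbers $N$ and $C_0$, and a finite set containing all the exponents $\nu$, depend only on the family.
\end{lemma}

{\bf Proof.} {\it Step 1.} Decompose $\R^m\times\R^2$ into $C^2$ cells so that, on each cell with two-dimensional fibers, $\partial_yK$ exists and has constant sign. The other cells have null fibers. It is enough to treat one cell, with fibers
$$\{(x,y)\colon x\in J_t,\ \gamma(t,x)<y<\tilde\gamma(t,x)\}.$$
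Reflecting $y$ if necessary, assume that $K$ is nonincreasing in $y$ there.

Suppose that $\gamma\equiv-\infty$ and that $K$ is not zero almost everywhere on the fiber. Then $K>\lambda>0$ on $F\times(-\infty,y_0)$ for some bounded set $F$ of positive measure. Long vertical rectangles give $\A_{pq}(K)=\infty$. So we may assume that $\gamma$ is finite. Put $k(t,x,s)=K(t,x,\gamma+s)$ for $0<s<\tilde\gamma-\gamma$, and $k=0$ otherwise. This gives (N1).

{\it Step 2.} Prepare $k$ in the variable $s$. Over each cell in the $(t,x)$ space, finitely many tame functions $b_i(t,x)>0$ cut $(0,\infty)$ into intervals. On the $i$-th interval,
\begin{equation}\label{prep}
k\approx |a_i(t,x)|\,|s-c_i(t,x)|^{\beta_i}.
\end{equation}
Next prepare all of the functions $a_i,b_i,c_i$ and $\partial_x^2\gamma$ simultaneously in $x$, and restrict to one of the resulting cells. Its fiber is a point, which we discard, or an interval on one side of a center $x_0(t)$. Translate and reflect so that $x_0=0$ and $x>0$ on the fiber.

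There is a $D\ge2$ with the following property. If $x,x'$ lie in the fiber and $\frac12\le x/x'\le2$, then each prepared function either vanishes at both points, or has values whose ratio is in $[1/D,D]$.

Fix such $x,x'$ and $s>0$. If $C$ is large enough, depending only on the family, there is an $s'\in[s/C,s]$ such that $s'/b\notin[\frac1{2D},2D]$ for every nonzero $b$ among the numbers $b_i(t,x)$, $|c_i(t,x)|$. Then $s'$ lies in the interval with the same index $i$ over $x$ and over $x'$. Also
$$|s'-c_i(t,x)|\approx\max\{s',|c_i(t,x)|\}\approx\max\{s',|c_i(t,x')|\}\approx|s'-c_i(t,x')|.$$
By \eqref{prep} and monotonicity,
$$k(x,s)\le k(x,s')\lesssim k(x',s')\le k(x',s/C).$$
This gives (N2).

{\it Step 3.} On the fiber, $\gamma''=a(t)x^\nu e$ with $\frac12<e<\frac32$. Suppose $\nu=-1$. We claim that $x'/x$ is bounded, uniformly over pairs $x,x'$ in the fibers with $a(t)\ne0$. If not, then for every $\rho>1$ there are such pairs with $x'=\rho x$. The supremum of $|\gamma'(x')-\gamma'(x)|/|a(t)|$ over these pairs is a tame function $\Phi(\rho)$, and
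$$\tfrac12\log\rho\le\Phi(\rho)\le\tfrac32\log\rho.$$
By the Preparation Theorem, $\Phi$ is comparable to a power of $\rho$ for large $\rho$. This is a contradiction.

{\it Step 4.} If $\nu\ne-1$ or $a(t)=0$, split the fiber into the union of the $I_j$ that it contains and at most two remaining intervals. In the other case, Step 3 splits the fiber into boundedly many intervals. Each of these extra intervals lies in one $I_j$. Map it affinely onto $I_0$, where the new $\gamma''$ vanishes or is comparable to a constant, so that we can take $\nu=0$. A dilation of $y$ now gives (N3) for every piece.
\endproof

\section{Necessity of the characteristic}
The adjoint of $f\mapsto K*f$ is the same operator conjugated by $z\mapsto-z$. Thus its $L^p\to L^q$ and $L^{q'}\to L^{p'}$ norms agree, and \eqref{norm} implies \eqref{test}. Let $T$ be the best constant in \eqref{test}. We prove
\begin{equation}\label{lower}
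\A_{pq}(K)\lesssim T.
\end{equation}

{\bf Case One: $\kappa=1$.} We have $K*\one_{B-B}\ge\int_BK$ on $B$, and $|B-B|=4|B|$. Hence $|B|^{1/q}\int_BK\lesssim T|B|^{1/p}$, which is \eqref{lower}.

\medskip
{\bf Case Two: $\kappa<1$.} By affine invariance, take $B=[0,1]^2$. Let $S=B\cap\{K>\lambda\}$ and $s=|S|>0$. For $\rho>0$ put
$$S'=\{z\colon z+[0,\rho]e_1\subset S\},\qquad S''=\{z\colon z+[0,\rho]e_2\subset S'\}.$$
These sets run over tame families, with $t$, the original $B$, $\lambda$ and $\rho$ as parameters. So the horizontal sections of $S$ and the vertical sections of $S'$ have at most $N_1$ components, with $N_1$ depending only on the family. It follows that $|S\setminus S''|\le2N_1\rho$.

Choose $\rho=s/(4N_1)$, so that $|S''|\ge s/2$. For $Q=[-\rho,0]^2$ we have $K*\one_Q\ge\lambda\rho^2$ on $S''$. The two inequalities in \eqref{test} give
$$\lambda s^{2-\frac2p+\frac1q}\lesssim T,\qquad \lambda s^{2-\frac2{q'}+\frac1{p'}}=\lambda s^{1-\frac1p+\frac2q}\lesssim T.$$
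One of these two exponents equals $\kappa$. This proves \eqref{lower}.

\section{Decay between arcs of different eccentricities}
Let $\gamma$ satisfy (N3) with $\gamma''\not\equiv0$. For each $I_j\subset\overline J$, put
\begin{equation}\label{hA}
h_j=2^{j(\nu+2)},\qquad A_j=2^jh_j,\qquad \int\varphi\,d\sigma_j=2^{-j}\int_{I_j}\varphi(x,\gamma(x))\,dx.
\end{equation}
The probability measure $\sigma_j$ is carried by a parallelogram of width $2^j$ and vertical side $\approx h_j$. We call $h_j/2^j=2^{j(\nu+1)}$ the eccentricity of the arc.

\medskip
{\bf Principal Lemma.} {\it Let $1<p<q<\infty$ with $(\frac1p,\frac1q)\in\Delta$. For arbitrary probability measures $\pi_j$ on $\R^2$,
\begin{equation}\label{principal}
\Big\|\sum_jA_j^\theta\,\sigma_j*\pi_j*f\Big\|_q\lesssim\|f\|_p .
\end{equation}
The constant depends only on $p,q,\nu,C_0$.}

\begin{remark}
For $\gamma(x)=x^m$ and $\pi_j=\delta_0$, this is the endpoint bound of Christ \cite{Ch}. Wang \cite{Wa} sums the pieces of a multi-parameter fractional integral by showing that their norms decay with the eccentricity. In \eqref{principal} the terms can all have comparable norms, so we look for decay in pairs of terms.
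\end{remark}

We begin with a familiar summation device; compare Stovall \cite{Sv}.

\begin{lemma}\label{sum}
Let $1<r<\infty$ and $\varepsilon>0$. Suppose that $F_j\ge0$ and
$$\|(F_jF_k)^{1/2}\|_r\le2^{-\varepsilon|j-k|}(a_ja_k)^{1/2}\qquad\text{for all }j,k.$$
Then $\|\sum F_j\|_r^r\le C_{r,\varepsilon}\sum a_j^r$.
\end{lemma}

{\bf Proof.} Fix an integer $M\ge r$, so $M\ge2$. We have $(\sum F_j)^r\le(\sum F_j^{r/M})^M$. Expand the right side. For a tuple $(j_1,\dots,j_M)$, let $\ell$ be the difference between its largest and smallest entries. Apply H\"older's inequality, keeping those two factors together:
$$\int\prod_{i=1}^MF_{j_i}^{r/M}\le2^{-2\varepsilon r\ell/M}\prod_{i=1}^Ma_{j_i}^{r/M}\le2^{-2\varepsilon r\ell/M}\sum_{i=1}^Ma_{j_i}^r.$$
For given $\ell$, an index occurs in at most $M(2\ell+1)^{M-1}$ tuples. Summing over $\ell$ finishes the proof.
\endproof

{\bf Proof of the Principal Lemma.} By monotone convergence, we may assume that there are finitely many $j$. Write $T_jf=A_j^\theta\sigma_j*\pi_j*f$.

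{\it Step 1: one arc.} Convolution with $dx$ on the graph of a $C^2$ function over a unit interval, with $|\gamma''|\ge1/C_0$, maps $L^{3/2}$ to $L^3$ with norm $\le C(C_0)$. This is the theorem of Littman \cite{Li}. Its proof by complex interpolation needs only the bound $|\widehat\sigma(\xi,\eta)|\lesssim|\eta|^{-1/2}$ from van der Corput's lemma, so $C^2$ regularity is enough. Rescaling $x$ by $2^j$ and $y$ by $h_j$, we obtain
\begin{equation}\label{one}
\|\sigma_j*f\|_3\lesssim A_j^{-1/3}\|f\|_{3/2}.
\end{equation}

{\it Step 2: two arcs.} Let $k\ge j+2$. On $I_j\times I_k$ consider
$$(x,x')\mapsto\big(x-x',\ \gamma(x)-\gamma(x')\big).$$
This map is injective because $\gamma'$ is strictly monotone. Its Jacobian is $|\gamma'(x)-\gamma'(x')|$. Integrating $|\gamma''|$ over $I_{j+1}$ and $I_{k-1}$ shows that the Jacobian is
$$\gtrsim\max\{2^{j(\nu+1)},2^{k(\nu+1)}\}=2^{(j+k)(\nu+1)/2}\,2^{|\nu+1||j-k|/2}.$$
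So the image of $\sigma_j\times\sigma_k$ under subtraction has density $\lesssim(A_jA_k)^{-1/2}2^{-|\nu+1||j-k|/2}$. By Jensen's inequality,
\begin{align*}
\int(\sigma_j*f)^{3/2}(\sigma_k*g)^{3/2}&\le\int(\sigma_j*f^{3/2})(\sigma_k*g^{3/2})\\
&\lesssim(A_jA_k)^{-1/2}\,2^{-|\nu+1||j-k|/2}\,\|f\|_{3/2}^{3/2}\|g\|_{3/2}^{3/2}.
\end{align*}
For $|j-k|\le1$, the same bound follows from \eqref{one} and the Cauchy--Schwarz inequality.

{\it Step 3: the whole triangle.} Put $\tau=3\theta\in(0,1]$. For some $1\le r\le\infty$,
$$\Big(\frac1p,\frac1q\Big)=\tau\Big(\frac23,\frac13\Big)+(1-\tau)\Big(\frac1r,\frac1r\Big).$$
Let $\|f\|_p=\|g\|_p=1$. Put $f_0=f^{2p/3}$ and $f_1=f^{p/r}$, with $f_1=1$ if $r=\infty$. Then $\|f_0\|_{3/2}=\|f_1\|_r=1$, and H\"older's inequality gives
$$\sigma_j*f\le(\sigma_j*f_0)^\tau(\sigma_j*f_1)^{1-\tau}.$$
Do the same for $g$. Use Step 2 on the first factors and $\|\sigma_j*f_1\|_r,\|\sigma_k*g_1\|_r\le1$ on the second. Since convolution with $\pi_j$ contracts $L^p$, we get
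\begin{equation}\label{bilinear}
\big\|(T_jf\cdot T_kg)^{1/2}\big\|_q\lesssim2^{-\varepsilon|j-k|}\big(\|f\|_p\|g\|_p\big)^{1/2},\qquad\varepsilon=\tfrac12\theta|\nu+1|>0.
\end{equation}
The point $(\frac1{q'},\frac1{p'})$ also lies in $\Delta$, with the same $\theta$. By reflection, \eqref{bilinear} holds for the adjoints $T_j^*$ with $(p,q)$ replaced by $(q',p')$.

{\it Step 4: summation.} Apply Lemma \ref{sum} to $F_j=T_j^*g_j$ with $g_j\ge0$. It gives
$$\Big\|\sum_jT_j^*g_j\Big\|_{p'}^{p'}\lesssim\sum_j\|g_j\|_{q'}^{p'}.$$
Let $\|f\|_p=1$ and $b_j=\|T_jf\|_q$. By duality,
\begin{equation}\label{input}
\sum_jb_j^p\lesssim1.
\end{equation}
The norm $\|(T_jf\cdot T_kf)^{1/2}\|_q$ is at most $(b_jb_k)^{1/2}$. By \eqref{bilinear}, it is also $\lesssim2^{-\varepsilon|j-k|}$. A weighted geometric mean of these bounds gives
$$\big\|(T_jf\cdot T_kf)^{1/2}\big\|_q\lesssim2^{-\varepsilon(1-p/q)|j-k|}\big(b_j^{p/q}b_k^{p/q}\big)^{1/2}.$$
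Since $p<q$, Lemma \ref{sum} applies again. With \eqref{input}, it yields $\|\sum T_jf\|_q^q\lesssim\sum b_j^p\lesssim1$.
\endproof

\section{Two model kernels}
\begin{lemma}\label{flat}
For any measurable $\gamma\colon\R\to\R$ and any $1<p<q<\infty$, the kernel $|x|^{\theta-1}|y-\gamma(x)|^{\theta-1}$ satisfies \eqref{norm}, with a constant independent of $\gamma$.
\end{lemma}

{\bf Proof.} Call the kernel $L$. Use Minkowski's inequality and the one-dimensional Hardy--Littlewood inequality in $y$, which is unaffected by translating the kernel. We get
$$\|(L*f)(x,\cdot)\|_q\lesssim\int|x-x'|^{\theta-1}\|f(x',\cdot)\|_p\,dx'.$$
Now apply the Hardy--Littlewood inequality in $x$.
\endproof

\begin{lemma}\label{curved}
Let $1<p<q<\infty$ with $\kappa<1$, and let $\gamma$ be as in Section 5. Then
$$L(x,y)=\sum_j\one_{I_j}(x)\,A_j^{\theta-1}\left(\frac{h_j}{|y-\gamma(x)|}\right)^{\kappa}$$
satisfies \eqref{norm}, with a constant depending only on $p,q,\nu,C_0$.
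\end{lemma}

{\bf Proof.} Put $u=1-\frac1p$ and $v=\frac1q$, so that $\kappa=\min\{2u+v,u+2v\}$. Define $p_0,q_0$ by
$$1-\frac1{p_0}=\frac u\kappa,\qquad\frac1{q_0}=\frac v\kappa.$$
Since $u,v>0$ and $u+v<\kappa$, we have $1<p_0<q_0<\infty$. The point $(\frac1{p_0},\frac1{q_0})$ lies on an edge of $\Delta$, and
$$\theta_0:=\frac1{p_0}-\frac1{q_0}=1-\frac{1-\theta}\kappa.$$
Put $w=\sum_j2^{-j}A_j^{\theta_0}\one_{I_j}$. Then $L(x,y)=w(x)^\kappa|y-\gamma(x)|^{-\kappa}$ almost everywhere.

Let $\|f\|_p=1$, and define
\begin{align*}
G(x,y)&=\int_Jw(x')\,f^{p/p_0}(x-x',y-\gamma(x'))\,dx',\\
H(x,y)&=\int_Jf^{p}(x-x',y-\gamma(x'))\,dx'.
\end{align*}
The Principal Lemma at $(p_0,q_0)$, with $\pi_j=\delta_0$, gives $\|G\|_{q_0}\lesssim1$. Also $\int H(x,y)\,dy\le1$ for every $x$.

We have $\kappa p/p_0+(1-\kappa)p=1$. So H\"older's inequality in $x'$ gives
$$(L*f)(x,y)\le\int|s|^{-\kappa}\,\big(G^\kappa H^{1-\kappa}\big)(x,y-s)\,ds.$$
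Define $r$ by $\frac1r=\frac1q+1-\kappa=\frac\kappa{q_0}+1-\kappa$. Then $1<r<q$. The Hardy--Littlewood and H\"older inequalities in $y$ imply
$$\|(L*f)(x,\cdot)\|_q\lesssim\big\|(G^\kappa H^{1-\kappa})(x,\cdot)\big\|_r\le\|G(x,\cdot)\|_{q_0}^{\kappa}.$$
Raise this to the power $q$ and integrate in $x$. Since $\kappa q=q_0$, the result follows.
\endproof

\section{Proof of Theorem A*}
By Section 4, it remains to prove \eqref{norm} with constant $\lesssim\A_{pq}(K)$ when the characteristic is finite. Each summand in Lemma \ref{decomp} is at most $K$, so its characteristic is at most $\A_{pq}(K)$. We may therefore assume that $K$ is a normal piece, and normalize so that $\A_{pq}(K)\le1$.

Use the notation \eqref{hA}, with $h_j=0$ if $\gamma''\equiv0$. Put $k_j(s)=\inf_{x\in I_j\cap J}k(x,s)$. By (N2), for $x\in I_j\cap J$,
\begin{equation}\label{sandwich}
k_j\big(y-\gamma(x)\big)\le K(x,y)\le C_0\,k_j\Big(\frac{y-\gamma(x)}{C_0}\Big).
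\end{equation}
The set $\{x\in I_j,\ 0<y-\gamma(x)\le s\}$ has area $2^js$, and $K\ge k_j(s)$ on it. By Taylor's formula, it lies in a parallelogram of area $\approx2^j(s+h_j)$. Using this parallelogram in \eqref{char}, we find
\begin{align}
k_j(s)&\lesssim(2^js)^{\theta-1}&&\text{for }s\ge h_j,\ s>0,\label{a}\\
k_j(s)&\lesssim A_j^{\theta-1}(h_j/s)^\kappa&&\text{for }0<s\le h_j,\text{ if }\kappa<1,\label{b}\\
2^j\int_0^{h_j}k_j(s)\,ds&\lesssim A_j^\theta&&\text{if }\kappa=1.\label{c}
\end{align}

Write $K=K^\flat+K^\sharp$, where $K^\flat$ is the restriction of $K$ to the union of the sets $\{x\in I_j,\ y-\gamma(x)\ge C_0h_j\}$. By \eqref{sandwich} and \eqref{a},
$$K^\flat(x,y)\lesssim\one_J(x)\,|x|^{\theta-1}|y-\gamma(x)|^{\theta-1}.$$
Thus $K^\flat$ is controlled by Lemma \ref{flat}. If $\gamma''\equiv0$, then $K^\sharp=0$ and we are done. Otherwise there are two cases.

Suppose $\kappa<1$. By \eqref{sandwich} and \eqref{b}, $K^\sharp$ is at most a constant times the kernel of Lemma \ref{curved}.

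Suppose $\kappa=1$. Let $\pi_j$ be the probability measure on the $y$-axis with density proportional to $k_j(s/C_0)\one_{(0,C_0h_j)}(s)$, omitting those $j$ for which this function vanishes. By \eqref{sandwich} and \eqref{c},
$$K^\sharp\,dx\,dy\lesssim\sum_jA_j^\theta\,\sigma_j*\pi_j$$
as measures. The Principal Lemma completes the proof.
\endproof

{\bf Proof of Corollary \ref{cor1}.} Let $M=\max_B|P|$. Then $|P|^{-a}\ge M^{-a}$ almost everywhere on $B$. The Remez inequality of Brudnyi and Ganzburg \cite{BG} gives
$$|B\cap\{|P|^{-a}>\lambda M^{-a}\}|\le C_m\lambda^{-1/(am)}|B|.$$
Since $am<\kappa$, the contribution of $B$ to \eqref{char} is $\approx|B|^{1-\theta}M^{-a}$ in both cases.
\endproof

{\bf Proof of Corollary \ref{cor2}.} Suppose $\A_{pq}(K)<\infty$. The dilations $(x,y)\mapsto(r^bx,r^cy)$ force the equality in \eqref{explicit}. The rectangles $[0,\delta]\times[1,2]$ and $[1,2]\times[0,\delta]$, with $\delta\to0$, give the second condition. On a small square centered on a real branch of multiplicity $n$, the kernel is comparable to the distance from the branch raised to the power $-an$. This gives the last two conditions.

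Conversely, assume \eqref{explicit}. After reflections, each real half-branch off the axes has the form $\gamma(x)=Cx^{c/b}$, $x>0$. It satisfies (N3) with $\nu=c/b-2\ne-1$. Remove from the plane a thin neighborhood $|y-\gamma(x)|\le\eta x^{c/b}$ of each half-branch. On what remains, homogeneity and the second condition give $K\lesssim|xy|^{\theta-1}$, and Lemma \ref{flat} applies. In each neighborhood, for $x\in I_j$,
$$K(x,y)\lesssim A_j^{\theta-1}\big(h_j/|y-\gamma(x)|\big)^{an},\qquad|y-\gamma(x)|\lesssim h_j.$$
Use Lemma \ref{curved} if $\kappa<1$. If $\kappa=1$, then $an<1$ makes the singularity integrable, and the Principal Lemma applies.
\endproof

{\bf Proof of Remark \ref{sharp}.} For $(p,q)=(2,4)$ we have $\theta=\frac14$ and $\kappa=1$. The kernel is an average of vertical translates of the measure $x^{-1/2}dx$ on the curve $y=x\log x$, $x>3$. A parallelogram $B$ meets this curve in boundedly many arcs. If it contains the arc over $[\alpha,\beta]$, then $|B|\gtrsim(\beta-\alpha)^3/\beta$, because $\gamma''\ge1/\beta$ there. The mass of that arc is at most
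$$2(\beta-\alpha)\beta^{-1/2}\le2\big((\beta-\alpha)^3/\beta\big)^{1/4}\lesssim|B|^{1/4}.$$
Hence $\A_{2,4}(K)<\infty$.

For an integer $\ell\ge3$, let $K_\ell$ be the part of $K$ with $\ell\le x<\ell+1$. Let $Q$ be the unit square. The function $K_\ell*\one_Q$ has integral $\approx\ell^{-1/2}$, and its support has area $\lesssim\log\ell$. By positivity and the Cauchy--Schwarz inequality,
$$\|K*\one_Q\|_2^2\ge\sum_\ell\|K_\ell*\one_Q\|_2^2\gtrsim\sum_\ell\frac1{\ell\log\ell}=\infty.$$
So the operator does not map $L^{4/3}$ to $L^2$. By duality, it does not map $L^2$ to $L^4$.
\endproof

\end{document}
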